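\documentclass[12pt]{amsart}
\usepackage{latexsym,amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\aL}{\underline{L}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[Critical SQG with curvature bounded below]
{The critical quasigeostrophic equation\\ on surfaces with curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the critical surface quasigeostrophic equation is globally well posed, for Lipschitz data of any size, on every closed oriented Alexandrov surface with curvature bounded below, in particular on the boundary of every convex body. Square integrable data give rise to solutions which become Lipschitz instantaneously. The geometry enters the gradient estimate only through the lower curvature bound and the diameter. A similar result holds on complete riemannian surfaces whose curvature and areas of unit balls are bounded below. The order of the dissipation is sharp: for any smaller order, local existence of Lipschitz solutions fails on some convex polyhedron.
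\end{abstract}

\maketitle

\section{\textbf{Introduction}}

On the euclidean plane the operator $\Lambda=\sqrt{-\Delta}$ has the explicit form
\[\Lambda f(x)=\frac{1}{2\pi}\,P.V.\int_{\mathbb{R}^2}\frac{f(x)-f(y)}{|x-y|^{3}}dy,\]
and the Riesz transforms have a similar one. These formulae, together with translation invariance, underlie the regularity theory of the critical surface quasigeostrophic equation
\begin{equation}\label{sqg}
\partial_t\theta+u\cdot\nabla\theta+\Lambda\theta=0,\qquad u=\nabla^{\perp}\psi,\qquad\psi=\Lambda^{-1}\theta.
\end{equation}
Global regularity in the flat case is due to Kiselev, Nazarov and Volberg \cite{KNV} and to Caffarelli and Vasseur \cite{CV}. Other proofs were found by Kiselev and Nazarov \cite{KN}, by Constantin and Vicol \cite{CVi}, who sharpened the pointwise inequality of \cite{CC}, and recently by Caselli \cite{Ca}.

The equation makes sense on any oriented surface, $\Delta$ being the Laplace-Beltrami operator. With this application in mind, Alonso-Or\'an, C\'ordoba and Mart\'inez \cite{ACM} obtained an integral representation of $(-\Delta)^s$ on compact manifolds, and on manifolds with Ricci curvature and injectivity radius bounded below. They used it to prove global regularity on the round sphere \cite{ACM1,ACM2}, where rotations take the place of translations. In smooth planar domains the problem was solved by Constantin, Ignatova and Nguyen \cite{CIN}, after \cite{CI,SV}. Their method needs no symmetry, but it freezes coefficients, which are assumed to be Lipschitz.

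How much geometry does the regularity of \eqref{sqg} really require? We show that a lower bound for the curvature is enough, and that the surface need not even be smooth. Recall that an Alexandrov surface with curvature $\geq-1$ is a surface with a length metric whose triangles are at least as thick as those of the hyperbolic plane \cite{BGP}. The boundary of any convex body in $\mathbb{R}^3$ is an example. The value $-1$ is a normalization, since \eqref{sqg} is invariant when lengths and time are multiplied by the same factor.

\begin{theorem}\label{alex}
Let $M$ be a closed oriented Alexandrov surface with curvature $\geq-1$ and diameter at most $D$. If $|M|^{-1}\int_M\theta_0^2\leq A^2$, then \eqref{sqg} has a global weak solution with datum $\theta_0$ such that, for every $\tau>0$,
\[\sup_{t\geq\tau}\big(\|\theta(t)\|_\infty+\Lip\theta(t)+\|u(t)\|_\infty\big)\leq C(D,A,\tau).\]
If $\|\theta_0\|_\infty+\Lip\theta_0\leq A$, the estimate holds with $\tau=0$ and the weak solution is unique.
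\end{theorem}

Here $\Lambda^{-1}$ annihilates constants. Writing $\E(f,h)=\langle\Lambda^{1/2}f,\Lambda^{1/2}h\rangle$ and $\E(f)=\E(f,f)$, a \emph{weak solution} is a weakly continuous curve in $L^2$ starting at $\theta_0$ such that
\[\|\theta(t)\|_2^2+2\int_0^t\E(\theta)\leq\|\theta_0\|_2^2,\qquad\frac{d}{dt}\langle\theta,\phi\rangle+\E(\theta,\phi)=\int_M\theta\,u\cdot\nabla\phi\]
for every $\phi\in W^{1,2}$ with bounded gradient.

The constant does not depend on the injectivity radius, on an upper bound for the curvature, or on the area, so the surface is allowed to collapse. Such a statement cannot be reached by perturbing the flat case. Near a conical point of angle $2\pi\beta<2\pi$ the velocity is typically no better than $C^{1/\beta-1}$, and these points may be dense, with $\beta$ arbitrarily close to one. Moreover, for $p>2$ the constant in the Calder\'on-Zygmund inequality is not controlled by a lower curvature bound \cite{DN}. Thus $\nabla u$ cannot be estimated by $\nabla\theta$ in the usual way.

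\subsection{The gradient estimate}

Theorem \ref{alex} follows from an estimate on smooth surfaces. Let $\mathcal{M}(N)$ be the class of complete, connected, oriented riemannian surfaces without boundary, with Gauss curvature $K\geq-1$, in which the ratio of the areas of any two unit balls is at most $N$. We also ask for bounded geometry (positive injectivity radius, and $K$ bounded with all its derivatives). This only serves to justify the computations and does not affect the estimate. On these surfaces we multiply the area by a constant so that $V(x,r)=|B(x,r)|$ satisfies $\inf_xV(x,1)=1$. We put $W^{\infty,2}=\bigcap_kW^{k,2}$. Our main result is the following.

\begin{theorem}\label{main}
Let $M\in\mathcal{M}(N)$ and $\theta_0\in W^{\infty,2}$. Then \eqref{sqg} has a solution in $C^\infty([0,\infty);W^{\infty,2})$, and
\[\sup_{t\geq\tau}\big(\|\theta(t)\|_{W^{1,2}}+\|\theta(t)\|_{W^{1,\infty}}+\|u(t)\|_\infty\big)\leq C(N,A,\tau)\]
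in each of the following cases:
\begin{itemize}
\item[(a)] $\tau>0$ and $\|\theta_0\|_2\leq A$;
\item[(b)] $\tau=0$ and $\|\theta_0\|_{W^{1,2}}+\|\theta_0\|_{W^{1,\infty}}\leq A$.
\end{itemize}
\end{theorem}

The proof replaces the Calder\'on-Zygmund theory by an integral bound for the Hessian in terms of a \emph{positive} measure. Write
\[[f]_R=\|\nabla f\|_\infty+R\|\Delta f\|_\infty+R^2\|\nabla\Delta f\|_\infty.\]

\begin{lemma}\label{hess}
Let $M\in\mathcal{M}(N)$, $0<R\leq1$, and let $f$ be smooth with $a=[f]_R<\infty$. There is a measure $\nu\geq0$ whose mean density $\bar\nu(x,s)=\nu(B(x,s))/V(x,s)$ satisfies
\[|\nabla^2f(x)|\leq\frac{Ca}{R}+C\int_0^R\bar\nu(x,s)\,ds\quad\text{a.e.},\qquad\sup_x\int_0^{8R}s\,\bar\nu(x,s)\,ds\leq Ca,\]
where $C$ depends at most on $N$.
\end{lemma}

In dimension two $s^2\bar\nu(x,s)$ is essentially increasing in $s$, so the second inequality forces it to decay like $1/\log(R/s)$. This logarithmic gain drives the proof. If the velocity has size $U$, it implies that nearby particles separate at an average speed which is only a power of $\log U$. A duality argument then gives a H\"older exponent $(\log U)^{-10}$, whence $U\lesssim(\log U)^{10}$ and $U$ is bounded. Unlike in the flat case, the problem is still critical after this step. We reach the Lipschitz bound because the lemma also provides a Dini condition for $\nabla u$ at each point.

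The same estimate covers the non compact surfaces considered in \cite{ACM}, with a weaker assumption in place of the one on the injectivity radius.

\begin{theorem}\label{complete}
Let $M$ be a complete oriented riemannian surface with $K\geq-1$ whose unit balls have area at least $v>0$. In each of the cases (a) and (b), with no further smoothness of $\theta_0$, there is a global weak solution satisfying the estimate of Theorem \ref{main} with a constant $C(v,A,\tau)$. In case (b) it is unique.
\end{theorem}

Finally, the order of the dissipation in Theorem \ref{alex} cannot be lowered, even for small data and short times.

\begin{theorem}\label{sharp}
For every $s\in(0,1)$ there are a convex polyhedral surface $M$ and data $\theta_0$ of arbitrarily small Lipschitz norm for which the equation
\[\partial_t\theta+\nabla^\perp\Lambda^{-1}\theta\cdot\nabla\theta+\Lambda^s\theta=0\]
has no distributional solution in $L^\infty(0,T;\Lip(M))$, for any $T>0$.
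\end{theorem}

We prove this last result first, since it is short and displays the mechanism which the critical dissipation has to overcome. Sections \ref{sheat} and \ref{shess} contain the notation, the tools related to the heat kernel and the proof of Lemma \ref{hess}. The main result is proved in Sections \ref{sholder} and \ref{slip}. Theorems \ref{alex} and \ref{complete} are deduced from it in Section \ref{slimit}.

\section{\textbf{Proof of Theorem \ref{sharp}: the supercritical case}}\label{ssharp}

Fix $\beta\in(\frac{1}{2-s},1)$ and a convex polyhedron with a vertex $o$ of total angle $2\pi\beta$. On its surface the eigenfunctions are Lipschitz, and every $f$ of Lipschitz norm one satisfies
\begin{equation}\label{facts}
\|f-e^{t\Delta}f\|_\infty\leq C\sqrt t,\qquad\Lip(e^{t\Delta}f)\leq C,\qquad\|\Lambda f\|_p\leq C_p\quad(p<\infty).
\end{equation}
These standard facts are inherited from smooth surfaces (see Remark \ref{inherit}). Since $\Lambda^sf=c\int_0^\infty(f-e^{t\Delta}f)t^{-1-s/2}dt$, the first two show that $\Lambda^s$ maps $\Lip$ into $C^{1-s}$.

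Take a conformal coordinate $x\in\mathbb{R}^2$ centered at $o$, in which the metric is $m^2|dx|^2$ with $m=\beta|x|^{\beta-1}$, so that $d(x,o)=|x|^\beta$. Let $\nabla_0$ and $\Delta_0=m^2\Delta$ be the euclidean operators. As $\beta>1/2$, we have $m^2\in L^q(dx)$ for some $q>2$. Therefore, if $f$ and $\Delta f$ belong to $L^p$ with $p$ large, $f$ is of class $C^{1,\gamma}$ in the coordinate $x$ for some $\gamma>0$. This applies to the eigenfunctions, and to $\Lambda^{-1}$ of a Lipschitz function. It also shows that $f\mapsto\nabla_0f(o)$ is continuous on the domain of $\Delta^2$. That domain contains a function equal to $x_1$ near $o$, so some eigenfunction $Y$ has $\nabla_0Y(o)\neq0$. We take as $\theta_0$ any nonzero multiple of
\[Y+\eta\,d(\cdot,o),\]
with $\eta>0$ so small that $\nabla_0\Lambda^{-1}\theta_0(o)\neq0$. After a rotation, $\nabla_0^\perp\Lambda^{-1}\theta_0(o)=(b,0)$ with $b>0$.

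Suppose that there is a solution $\theta\in L^\infty(0,T;\Lip)$. It is continuous in time with values in $L^2$. By the H\"older bounds above, $\nabla_0\psi$ and $\Lambda^s\theta$ are continuous in $(t,x)$ near $o$. Away from the vertex, $\theta$ is then locally Lipschitz in space and time. By mollification,
\begin{equation}\label{traj}
\frac{d}{dt}\theta(t,x(t))=-\Lambda^s\theta(t,x(t))\qquad\text{whenever}\quad\dot x=m^{-2}\nabla_0^\perp\psi,\quad x\neq0.
\end{equation}
In the variables $x=\epsilon y$, $t=\beta^2b^{-1}\epsilon^{2\beta-1}\sigma$, the trajectories which avoid the origin converge, as $\epsilon\to0$, to those of
\[\frac{dy}{d\sigma}=|y|^{2-2\beta}(1,0).\]
This flow goes from $(-1,h)$ to $(1,h)$ in time $T_h=\int_{-1}^1(y_1^2+h^2)^{\beta-1}dy_1$. For small $h>0$ the difference $T_h-T_{2h}$ is small and at least $ch^{2\beta-1}$. Hence the particle which reaches $(1,2h)$ at time $T_h$ starts at $(-1-\ell,2h)$, with $ch^{2\beta-1}\leq\ell\leq1$.

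Fix $h$ and follow two true trajectories starting at $\epsilon(-1,h)$ and $\epsilon(-1-\ell,2h)$. Their initial values of $\theta$ differ by at least $c\epsilon^\beta h^{2\beta-1}-C\epsilon$. Up to $\sigma=T_h$, \eqref{traj} changes this difference by $O(\epsilon^{2\beta-1}\epsilon^{\beta(1-s)})$, which is $o(\epsilon^\beta)$ by the choice of $\beta$. Their final distance is at most $C\epsilon^\beta(h+o(1))$. Letting $\epsilon\to0$ we obtain $\sup_t\Lip\theta(t)\geq ch^{2\beta-2}$, which is absurd for small $h$. \qed

\section{\textbf{The heat kernel}}\label{sheat}

Until Section \ref{slimit} we assume $M\in\mathcal{M}(N)$. In this section and the next, implicit constants depend only on $N$. We write $\aL^p(B)$ for the $L^p$ space of the normalized (probability) measure on a set $B$. The Bishop-Gromov inequality reads
\begin{equation}\label{bg}
\partial_r\log V(x,r)\leq2/r+1.
\end{equation}
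In particular $V(x,R)\lesssim(R/r)^2V(x,r)$ and $r^2\lesssim V(x,r)\lesssim1$ for $r\leq R\leq10$.

The semigroup $H_t=e^{t\Delta}$ preserves constants. For $t\leq1$ its kernel satisfies \cite{LY,Da}
\begin{equation}\label{ly}
G_t+\sqrt t\,|\nabla_xG_t|+t|\Delta_xG_t|\lesssim\frac{e^{-cd^2/t}}{V(x,\sqrt t)},\qquad G_t\gtrsim\frac{1}{V(x,\sqrt t)}\ \text{ if }d\leq8\sqrt t,
\end{equation}
where $d=d(x,y)$. We shall also use Bakry's inequalities \cite{Ba}: $|\nabla H_tf|\leq e^tH_t|\nabla f|$ and, for $2\leq p<\infty$,
\begin{equation}\label{bakry}
\|\nabla f\|_p\lesssim p\,(\|\Lambda f\|_p+\|f\|_p),\qquad\|\Lambda f\|_p\lesssim p\,(\|\nabla f\|_p+\|f\|_p).
\end{equation}
The linear growth in $p$ is due to Carbonaro and Dragi\v cevi\'c \cite{CD}, who bound the norm of $\nabla(1-\Delta)^{-1/2}$ by $12(p-1)$ on $L^p$ and on its dual. This gives \eqref{bakry} because $(1-\Delta)^{1/2}-\Lambda$ is an average of the contractions $H_t$.

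As in \cite{ACM} we start from $\Lambda f=c_*\int_0^\infty(f-H_tf)t^{-3/2}dt$, with $c_*=1/(2\sqrt\pi)$. It yields
\[\E(f,h)=\frac12\iint(f(x)-f(y))(h(x)-h(y))k(x,y)\,dxdy,\qquad k=c_*\int_0^\infty G_t\frac{dt}{t^{3/2}}.\]
By \eqref{ly}, $k\lesssim1$ for $d\geq1$, and
\begin{equation}\label{kernel}
k(x,y)\approx\frac{1}{d\,V(x,d)}\quad(d\leq2),\qquad\int\min\Big(\frac{d^2}{r^2},1\Big)k(x,y)\,dy\lesssim\frac1r\quad(r\leq1).
\end{equation}

We need a Sobolev inequality which survives collapse:
\begin{equation}\label{sob}
\|V(\cdot,r)^{1/4}f\|_4^2\lesssim r\E(f)+\|f\|_2^2\qquad(r\leq1).
\end{equation}
It follows from Hedberg's argument \cite{He}. Let $h=(1-r^2\Delta)^{1/4}f$, so that $\|h\|_2^2$ is at most the right hand side and $f=c\int_0^\infty e^{-t}t^{-3/4}H_{r^2t}h\,dt$. The quantity $e^{-t}|H_{r^2t}h(x)|$ is bounded both by $h^*(x)=\sup_t|H_th(x)|$ and by $C(tV(x,r))^{-1/2}\|h\|_2$. Integrating the minimum of the two gives $V(x,r)f(x)^4\lesssim h^*(x)^2\|h\|_2^2$, and $\|h^*\|_2\lesssim\|h\|_2$ by Stein's maximal theorem \cite{St}. For $r=1$ we obtain $\|f\|_4^2\lesssim\E(f)+\|f\|_2^2$.

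We localize by means of weights.

\begin{lemma}\label{weight}
Fix $x_0\in M$ and $r\leq1$, and put
\[V_s=V(x_0,s),\qquad\lambda(x)=r+\min(d(x,x_0),1),\qquad\varphi=\varphi_r=(r/\lambda)^{1/4}V_\lambda^{-1/2}.\]
Then
\begin{equation}\label{w1}
V(x,r)\gtrsim(r/\lambda)^2V_\lambda\gtrsim V_r^2\varphi^2.
\end{equation}
If $u$ is divergence free, $|u|\leq U$ with $U\geq1$, and $z\in W^{1,2}$, then
\begin{equation}\label{w2}
\int z\varphi^2u\cdot\nabla z+\E(z,z\varphi^2)\geq\E(z\varphi)-\frac{CU}{r}\|z\varphi\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
The first inequality in \eqref{w1} follows from \eqref{bg}. The second follows from $V_r\lesssim(r/\lambda)V_\lambda$, which only needs a proof when $\lambda>10r$. In that case take $y$ at distance $\lambda/4$ from $x_0$. The ball $B(x_0,r)$ lies in an annulus of width $2r$ around $y$, whose area is $O(r/\lambda)V(y,\lambda/4+r)$ by \eqref{bg}, and $B(y,\lambda/4+r)\subset B(x_0,\lambda)$.

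By \eqref{bg} again, $|\nabla\varphi|\lesssim\varphi/r$, which takes care of the drift in \eqref{w2}. Next,
\begin{equation}\label{ims}
\E(z,z\varphi^2)=\E(z\varphi)-\frac12\iint z(x)z(y)(\varphi(x)-\varphi(y))^2k,
\end{equation}
so it suffices to show that $\int(\varphi(x)-\varphi(y))^2k\,dy\lesssim\varphi(x)^2/r$. Write $\lambda=\lambda(x)$. Where $\lambda(y)\geq\lambda/2$ we have $|\varphi(x)-\varphi(y)|\lesssim\varphi(x)\min(d/r,1)$, and \eqref{kernel} applies. The other points $y$ lie in $B(x_0,\lambda/2)$ and satisfy $d(x,y)\geq\lambda/2$, so that $k\lesssim1/(\lambda V_\lambda)\leq\varphi(x)^2/r$. For them we use $\varphi(x)\leq\varphi(y)$ and $\int_{B(x_0,1)}\varphi^2\lesssim1$.
\end{proof}

Finally we decompose the stream function $\psi=\psi_0^\infty$ according to scale:
\[\psi_r^R=\frac{2}{\sqrt\pi}\int_r^RH_{\sigma^2}\theta\,d\sigma.\]
For $R=\infty$ the gradient converges in $L^2$ and the function is defined up to a constant. For $\sigma\leq1$ and $0\leq\alpha\leq1$ we have
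\begin{equation}\label{pieces}
[H_{\sigma^2}\theta]_\sigma\lesssim\sigma^{\alpha-1}\sup_{x\neq y}\frac{|\theta(x)-\theta(y)|}{d(x,y)^\alpha},\qquad[\psi_1^\infty]_1\lesssim\|\theta\|_2.
\end{equation}
The first bound follows from \eqref{ly} after subtracting a constant. For the second, the spectral theorem gives $\psi_1^R=H_1F$ with $\|\nabla F\|_2\leq\|\theta\|_2$, and we use $|\nabla H_1F|\leq eH_1|\nabla F|$, $\|\Delta H_{1/2}F\|_2\lesssim\|\nabla F\|_2$ and \eqref{ly}.

The small scales satisfy, for $r\leq1$, $2\leq p<\infty$ and any ball $B$ of radius $r$,
\begin{equation}\label{high}
\|\Lambda\psi_0^r\|_p\leq2\|\theta\|_p,\qquad\|\nabla\psi_0^r\|_{\aL^p(B)}\lesssim p\|\theta\|_\infty.
\end{equation}
Indeed, $\Lambda\psi_0^r=\operatorname{erf}(r\Lambda)\theta=\theta-\frac2\pi\int_0^{\pi/2}H_{r^2/\sin^2\omega}\theta\,d\omega$, which proves the first inequality. Together with \eqref{bakry} it proves the second for $\theta1_{2B}$. If $\theta$ vanishes on $2B$, then $|\nabla H_{\sigma^2}\theta|\lesssim\|\theta\|_\infty/r$ on $B$ by \eqref{ly}.

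\section{\textbf{The Hessian}}\label{shess}

\begin{proof}[Proof of Lemma \ref{hess}]
Let $v=|\nabla f|$. Bochner's formula
\begin{equation}\label{bochner}
\tfrac12\Delta|\nabla f|^2=|\nabla^2f|^2+\nabla f\cdot\nabla\Delta f+K|\nabla f|^2
\end{equation}
gives $\Delta(v^2+\epsilon)^{1/2}\geq-|\nabla\Delta f|-|\nabla f|\geq-a/R^2$. Hence
\[\nu=\Delta v+a/R^2\]
is a nonnegative measure. Testing against cut off functions shows that its mass on unit balls is bounded, so we may write
\begin{equation}\label{repr}
\int_0^{R^2}H_t\nu\,dt=H_{R^2}v-v+a.
\end{equation}
The right hand side is at most $2a$ and the left hand side is lower semicontinuous. The lower bound in \eqref{ly} therefore gives the second assertion at every point. Since $s^2\bar\nu(x,s)\lesssim\sigma^2\bar\nu(x,\sigma)$ for $s\leq\sigma\leq8R$ by \eqref{bg}, we also get
\begin{equation}\label{log}
s^2\bar\nu(x,s)\lesssim\frac{a}{\log(8R/s)}\qquad(s\leq4R).
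\end{equation}
Differentiating \eqref{repr} and using \eqref{ly} we find, almost everywhere,
\[|\nabla v(x)|\lesssim\frac aR+\int_M\int_0^R\frac{e^{-cd^2/s^2}}{V(x,s)}\,ds\,d\nu(z),\qquad d=d(x,z).\]
If $d\leq R/2$, the inner integral is $\lesssim\int_d^Rds/V(x,s)$, and these points contribute $O(\int_0^R\bar\nu\,ds)$. Otherwise it is $\lesssim Re^{-cd^2/2R^2}/V(x,R)$. By \eqref{bg}, \eqref{log} and a covering argument, $\nu(B(x,jR))\lesssim aR^{-2}e^{Cj}V(x,R)$, so those points contribute $O(a/R)$.

Where $\nabla f\neq0$ we have $\nabla v=\nabla^2f(e,\cdot)$ with $e=\nabla f/v$. A symmetric $2\times2$ matrix is determined by one row and its trace, so $|\nabla^2f|\lesssim|\nabla v|+|\Delta f|$. On the set $\{\nabla f=0\}$ the Hessian vanishes almost everywhere.
\end{proof}

For a vector field $u$ let
\[L_u(x,y)=u(x)\cdot\nabla_xd(x,y)+u(y)\cdot\nabla_yd(x,y)\]
be the rate at which it separates $x$ and $y$. Almost every pair is joined by a unique minimizing geodesic $\gamma_{xy}$, and $|L_{\nabla^\perp f}|\leq\int_{\gamma_{xy}}|\nabla^2f|$. Lemma \ref{hess} will be used through the following three consequences.

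\begin{corr}\label{cor}
Let $a=[f]_R$ with $R\leq1$, and $B_r=B(x_0,r)$. For $r\leq R/4$ and $p\geq2$,
\begin{gather}
\|L_{\nabla^\perp f}\|_{\aL^p(B_r\times B_r)}\lesssim\frac{pa}{\log(R/r)},\label{c1}\\
\int|\nabla^2f|\,\phi^2\lesssim\frac{a}{\log(R/r)}\E(\phi)+\frac ar\|\phi\|_2^2.\label{c2}
\end{gather}
Moreover, summing over dyadic $r$,
\begin{equation}\label{c3}
\sum_{r\leq R/4}r\|\nabla^2f\|_{\aL^{4/3}(B_r)}\lesssim a.
\end{equation}
\end{corr}

\begin{proof}
Put $m(r)=ar/R+r\int_{4r}^{2R}\bar\nu(x_0,s)ds$. By \eqref{log} and Lemma \ref{hess},
\[r^2\bar\nu(x_0,4r)\lesssim m(r)\lesssim\frac{a}{\log(R/r)},\qquad\sum_{r\leq R/4}m(r)\lesssim a.\]
Splitting the integral of Lemma \ref{hess} at $s=2r$ we obtain, for almost every $x\in B_{2r}$,
\begin{equation}\label{local}
r|\nabla^2f(x)|\lesssim m(r)\Big(1+\frac1r\int_0^{2r}\!\!\int\frac{1_{B(z,s)}(x)}{\kappa(z,s)}\,d\hat\nu(z)\,ds\Big).
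\end{equation}
Here $\hat\nu$ is the normalized restriction of $\nu$ to $B_{4r}$, and $\kappa=V(z,s)/V(x_0,r)\gtrsim(s/r)^2$. The norm of the integrand in $\aL^{4/3}(B_r)$ is at most $\kappa^{-1/4}\lesssim(r/s)^{1/2}$. Minkowski's inequality gives \eqref{c3}.

The segment inequality of Cheeger and Colding \cite[Theorem 2.11]{ChC} states that, for $F\geq0$, the mean of $\int_{\gamma_{xy}}F$ over $B_r\times B_r$ is $\lesssim r|B_r|^{-1}\int_{B_{2r}}F$. In particular null sets may be ignored. The function $r^{-1}\int_{\gamma_{xy}}1_{B(z,s)}$ thus has mean $O(\kappa)$, and it is at most $2s/r$ because $\gamma_{xy}$ is minimizing. After division by $\kappa$, its norm in $\aL^p(B_r\times B_r)$ is
\[\lesssim\big(s/(r\kappa)\big)^{1-1/p}\lesssim(r/s)^{1-1/p}.\]
Integrating \eqref{local} along $\gamma_{xy}$ and using Minkowski's inequality we get \eqref{c1}.

For \eqref{c2} we use $|\nabla^2f(x)|\lesssim a/r+\int_0^r\bar\nu(x,s)ds$. The last term contributes at most a constant times the integral in $d\nu(z)$ of the left hand side of the Hardy inequality
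\begin{equation}\label{hardy}
\int_0^r\|\phi\|_{\aL^2(B(z,s))}^2ds\lesssim\frac{r^2}{V(z,r)}\Big(\iint_{B(z,r)^2}|\phi(x)-\phi(y)|^2k+\frac1r\int_{B(z,r)}\phi^2\Big).
\end{equation}
Granting this, Fubini's theorem and \eqref{log} finish the proof. To see \eqref{hardy}, let $r_j=2^{-j}r$, $B^j=B(z,r_j)$ and $b_j=r_j^{1/2}\|\phi\|_{\aL^2(B^j)}$. By the triangle inequality on $B^{j+1}\times B^j$,
\[b_{j+1}\leq2^{-1/2}b_j+Ce_j,\qquad e_j^2=\frac{r_j^2}{|B^j|}\iint_{B^j\times B^j}\frac{|\phi(x)-\phi(y)|^2}{r_j|B^j|}.\]
Hence $\sum b_j^2\lesssim b_0^2+\sum e_j^2$. Now $r_j^2/|B^j|\lesssim r^2/V(z,r)$, and the sum of $1/(r_j|B^j|)$ over those $j$ with $x,y\in B^j$ is $\lesssim k(x,y)$ by \eqref{kernel}.
\end{proof}

\section{\textbf{Proof of Theorem \ref{main}: the H\"older estimate}}\label{sholder}

In bounded geometry the usual energy method gives a local solution in $W^{\infty,2}$, which persists while its Sobolev norms stay bounded. We estimate such a solution on an interval $[0,T]$, with constants independent of $T$.

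We begin with the linear equation $\partial_t\theta+u\cdot\nabla\theta+\Lambda\theta=0$, where $u$ is divergence free and $\theta,u\in C^\infty([0,T];W^{\infty,2})$. Following Kiselev and Nazarov \cite{KN}, we fix $t$ and consider the dual equation
\begin{equation}\label{dual}
\partial_s\rho-u(t-s)\cdot\nabla\rho+\Lambda\rho=0,
\end{equation}
for which $\int\theta(t-s)\rho(s)$ is constant. For smooth convex $\Phi$ with $\Phi(0)=\Phi'(0)=0$ we have
\begin{equation}\label{convex}
\frac{d}{ds}\int\Phi(\rho)=-\E(\Phi'(\rho),\rho)\leq0.
\end{equation}
Thus \eqref{dual} preserves positivity and integrability, and testing against wide cut off functions shows that it preserves mass. For a probability density, \eqref{sob} gives $\|\rho\|_2^3\lesssim\E(\rho)+\|\rho\|_2^2$, so Nash's argument \cite{Na} yields $\|\rho(s)\|_2\lesssim1+1/s$. Hence
\begin{equation}\label{linf}
\|\theta(t)\|_2\leq\|\theta_0\|_2,\qquad\|\theta(t)\|_\infty\leq\|\theta_0\|_\infty,\qquad\|\theta(t)\|_\infty\lesssim(1+1/t)\|\theta_0\|_2.
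\end{equation}
There is also a local version. If $|u|\leq U$ with $U\geq1$, and $B$ is a ball of radius $R\leq1$, then
\begin{equation}\label{nash}
|B|^{1/2}\|\rho(s)\|_{L^2(B)}\lesssim U+R/s.
\end{equation}
Indeed, let $\varphi=\varphi_R$ be centered at the center of $B$ and $f=|B|\rho\varphi$. H\"older's inequality gives $\|\rho\varphi\|_2^3\leq\|\rho\varphi^{3/2}\|_4^2$. By \eqref{w1} and \eqref{sob} this implies $\|f\|_2^3\lesssim R\E(f)+\|f\|_2^2$. Then \eqref{w2} yields $R\frac{d}{ds}\|f\|_2^2\leq-c\|f\|_2^3+CU\|f\|_2^2$, and \eqref{nash} follows.

In the next statement the size of the drift only determines an exponent of integrability. This is our substitute for galilean invariance.

\begin{proposition}\label{holder}
Suppose that $|u|\leq U$, with $p=\log U\geq8$, and that $\|L_u\|_{\aL^p(B\times B)}\leq Q$, with $Q\geq2$, at all times and for all balls of radius at most $1/2$. Suppose also that $|\theta(0,x)-\theta(0,y)|\leq A\min(1,d(x,y)/\delta)$ for some $\delta\in[0,1]$. Then
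\[|\theta(t,x)-\theta(t,y)|\leq CA\Big(\frac{d(x,y)}{\min(t+\delta,1)}\Big)^\alpha,\qquad\alpha=cQ^{-5},\]
where $c,C>0$ depend only on $N$.
\end{proposition}

\begin{proof}
Fix $t$ and two points $x_1,x_2$ at distance $r\leq1/8$. Let $\rho_1,\rho_2$ solve \eqref{dual}, starting from smooth probability densities supported in $B(x_1,r)$ and $B(x_2,r)$. Write $\bar d=\min(d,1)$.

\emph{Step 1: the two densities travel together.} We claim that
\begin{equation}\label{moment}
\iint\bar d^{\,1/4}\rho_1(s,x)\rho_2(s,y)\lesssim Qr^{1/4}\qquad(s\leq\min(r,t)).
\end{equation}
Choose a smooth nondecreasing $\eta(d)\approx(r+\bar d)^{1/4}$, with $\eta'$ supported in $[r/2,1/4]$, $\eta'\lesssim d^{-3/4}$ and $|\eta''|\lesssim r^{-7/4}$. Let $\eta_y=\eta(d(\cdot,y))$. By the Laplacian comparison theorem, $\Delta\eta_y\leq Cr^{-7/4}$ in the sense of distributions. Also, $\eta_y$ is bounded in $C^{1/4}$. Thus $H_\sigma\eta_y-\eta_y\leq C\min(\sigma r^{-7/4},\sigma^{1/8})$, and $-\Lambda\eta_y\leq Cr^{-3/4}$. Therefore $F(s)=\iint\eta(d)\rho_1\rho_2$ satisfies
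\[F'\leq Cr^{-3/4}+\iint\eta'(d)|L_u|\rho_1\rho_2.\]
Let $R\in(r/2,1/4]$ be dyadic. The pairs with $R/2<d\leq R$ are covered by sets $B\times B$, where the balls $B$ have radius $2R$ and bounded overlap. By H\"older's inequality, interpolation between $L^1$ and $L^2$, and \eqref{nash},
\[\iint_{B\times B}|L_u|\rho_1\rho_2\leq Q\Big(\frac{CUR}{s}\Big)^{4/p}\Big(\int_B\rho_1\int_B\rho_2\Big)^{1-2/p}\lesssim Q\Big(\frac Rs\Big)^{1/2}\int_B(\rho_1+\rho_2).\]
We used here that $U^{1/p}=e$. Summing in $B$ and $R$ gives $F'\lesssim r^{-3/4}+Qr^{-1/4}s^{-1/2}$. Since $F(0)\lesssim r^{1/4}$, the claim follows.

\emph{Step 2: they overlap.} Put $R=C_1Q^4r$, and assume that $R\leq1$ and $r\leq t$. If $C_1\geq8$ is large, \eqref{moment} shows that $\{d>R\}$ has $\rho_1\otimes\rho_2$ measure at most $1/8$. Let $h=\rho_1-\rho_2$, $P=\{h>0\}$ and $m(s)=\int h_+=\int h_-\leq1$. Approximating the positive part by smooth convex functions in \eqref{convex} and using Fatou's lemma, we get in the sense of distributions
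\[-m'\geq\iint_{P\times P^c}(h_+(x)+h_-(y))k\gtrsim\frac1R\Big(\int h_+q_-+\int h_-q_+\Big).\]
Here $q_+(x)$ and $q_-(x)$ are the fractions of $B(x,2R)$ occupied by $P$ and by $P^c$, and we used \eqref{kernel}. If $d(x,y)\leq R$, then $q_-(x)+q_+(y)\gtrsim1$, because both balls contain $B(x,R)$. Hence, as long as $m\geq1/2$,
\[-m'\gtrsim\frac1R\iint_{d\leq R}h_+(x)h_-(y)\geq\frac1R\Big(m^2-\frac18\Big)\geq\frac{1}{8R}.\]
We conclude that at time $s=r$ the mass of $\min(\rho_1,\rho_2)$ is at least $c_0=c_1Q^{-4}\leq1/2$, with $c_1>0$ depending only on $N$. Remove from both densities a common part of mass exactly $c_0$, and let $\pi$ be the normalized product of what is left. Then $\pi\leq4\rho_1\otimes\rho_2$ and
\begin{equation}\label{coupling}
\int\theta(t)\,(\rho_1(0)-\rho_2(0))=(1-c_0)\iint\big(\theta(t-r,x)-\theta(t-r,y)\big)d\pi.
\end{equation}

\emph{Step 3: conclusion.} Let $\ell(t)=\min(t+\delta,1)$, $\alpha\leq1/4$, and
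\[Z=\sup_{t,x_1,x_2}\ \ell(t)^\alpha\,\frac{|\theta(t,x_1)-\theta(t,x_2)|}{\bar d(x_1,x_2)^\alpha}<\infty.\]
By duality the oscillation of $\theta(t)$ is at most $A$. So if $r=d(x_1,x_2)\geq\ell(t)/(C_1Q^4)$, the quotient is at most $A(C_1Q^4)^\alpha\lesssim A$. For smaller $r$ we let $\rho_i(0)$ concentrate at $x_i$. If $t<r$, then $\delta\geq\ell(t)/2$, and duality up to $s=t$, together with \eqref{moment} and Jensen's inequality, bounds the quotient by $A(CQ)^{4\alpha}\lesssim A$. If $t\geq r$, then $\ell(t-r)\geq\ell(t)/2$, and \eqref{coupling} bounds it in the same way by
\[(1-c_0)(CQ)^{4\alpha}Z\leq e^{-c_0/2}Z,\]
provided that $\alpha=cQ^{-5}$ with $c$ small. Thus $Z\leq\max(CA,e^{-c_0/2}Z)$, and $Z\leq CA$.
\end{proof}

We return to \eqref{sqg}. From now on constants may depend on $N$, $A$ and $\tau$. In case (a) we shall discard an initial time interval of length $\tau/10$ a few times, moving the origin of time accordingly. By \eqref{linf} we may thus assume $\|\theta\|_2+\|\theta\|_\infty\lesssim1$. Define
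\[U(t_1)=e^8+\sup_{t_1\leq t\leq T}\Big(2\int_0^1[H_{\sigma^2}\theta(t)]_\sigma\,d\sigma+[\psi_1^\infty(t)]_1\Big),\]
which is finite by \eqref{pieces}. On $[t_1,T]$, with $U=U(t_1)$, we have $|u|\leq U$ and $[\psi_R^\infty]_R\leq U$ for all $R\leq1$. We claim that the hypothesis of Proposition \ref{holder} holds there with
\begin{equation}\label{Q}
Q=C(\log U)^2.
\end{equation}
Given a ball $B$ of radius $r\leq1/2$, let $J=\lceil U\rceil$, $r_j=\min(2^jr,1)$, and split
\[\psi=\psi_0^r+\sum_{j<J}\psi_{r_j}^{r_{j+1}}+\psi_{r_J}^\infty.\]
We estimate the contribution of each term to $\|L_u\|_{\aL^p(B\times B)}$. The first gives $O(p)$ by \eqref{high}. By \eqref{pieces}, $[\psi_{r_j}^{r_{j+1}}]_{r_j}\lesssim1$, so the $j$th term gives $O(p/(1+j))$, by \eqref{c1} if $j\geq2$ and trivially otherwise. The last gives $O(pU/J)=O(p)$ by \eqref{c1} if $r_J<1$, and $O(1)$ by \eqref{pieces} if $r_J=1$. The sum is $O(p\log J)$, which is \eqref{Q}.

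The proposition therefore applies with $1/\alpha\lesssim(\log U)^{10}$. In case (b) we take $t_1=0$ and $\delta=1$. Then \eqref{pieces} gives
\[U\lesssim1+\int_0^1\sigma^{\alpha-1}d\sigma\lesssim(\log U)^{10},\]
so $U\lesssim1$. In case (a) we start at a time $t_1\leq\min(1,T/2)$ with $\delta=0$, and obtain
\[U(2t_1)\leq C+C\int_0^1\min\big(1,(\sigma/t_1)^\alpha\big)\frac{d\sigma}{\sigma}\leq\frac12U(t_1)+C\log\frac{2}{t_1}.\]
Since $U(0)<\infty$, iteration along $2^{-j}t_1$ gives $U(t_1)\lesssim\log(2/t_1)$. One more application of the proposition gives a H\"older bound with a fixed exponent.

In both cases we may now assume that $\|\theta\|_2+\|\theta\|_{C^\alpha}\lesssim1$ on $[0,T]$, for some $\alpha=\alpha(N,A,\tau)\in(0,1/4]$. By \eqref{pieces}, for $R\leq1/2$,
\begin{equation}\label{known}
[\psi_R^{2R}]_R+\|\nabla\psi_0^{2R}\|_\infty\lesssim R^\alpha,\qquad[\psi_R^\infty]_R+\|u\|_\infty\lesssim1.
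\end{equation}

\section{\textbf{Proof of Theorem \ref{main}: the Lipschitz estimate}}\label{slip}

Let $w=|\nabla\theta|$ and $S=|\nabla^2\psi|=|\nabla u|$. Differentiating \eqref{sqg} and using the formula for $\Lambda$ we obtain
\begin{equation}\label{grad}
\frac12(\partial_t+u\cdot\nabla)w^2+c_*w\int_0^\infty\big(w-|\nabla H_\sigma\theta|\big)\frac{d\sigma}{\sigma^{3/2}}\leq Sw^2.
\end{equation}
Put $\alpha_q=\alpha(1-2/q)$ and fix, for the rest of the proof, $p\geq4$ such that $\alpha_p>2/p$.

\subsection{The strain as a quadratic form}
We claim that for every $\epsilon>0$
\begin{equation}\label{form}
\int S\phi^2\leq\epsilon\,\E(\phi)+C_\epsilon(1+\|w\|_p)^{p/(p-2)}\|\phi\|_2^2.
\end{equation}
Multiplying \eqref{bochner} by $\phi^2$ and integrating by parts gives
\begin{equation}\label{cacc}
\|\phi\nabla^2f\|_2\lesssim\|\nabla f\|_\infty\|\phi\|_{W^{1,2}}+\|\phi\Delta f\|_2.
\end{equation}
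Take $f=\psi_0^R$. Then $\|\nabla f\|_\infty\lesssim R^\alpha$, and $\|\Delta f\|_p\leq2\|\Lambda\theta\|_p\lesssim1+\|w\|_p$ by \eqref{high} and \eqref{bakry}. By \eqref{sob} and interpolation,
\[\|\phi\Delta f\|_2\lesssim\|\Delta f\|_p\|\phi\|_{W^{1,2}}^{2/p}\|\phi\|_2^{1-2/p}.\]
If $R$ is small in terms of $\epsilon$, Young's inequality yields $\|\phi\nabla^2f\|_2\leq\|(\frac\epsilon2\Lambda+b)\phi\|_2$, with $b=C_\epsilon(1+\|w\|_p)^{p/(p-2)}$. The square root is operator monotone (the L\"owner-Heinz inequality, cf. \cite{Ka}), so $|\nabla^2f|\leq\frac\epsilon2\Lambda+b$ as quadratic forms. For the remaining part $\psi_R^\infty$ we use \eqref{known} and \eqref{c2} with $r/R$ small. This proves \eqref{form}.

\subsection{Integral bounds for the gradient}
Let $q\in\{2,p\}$, $y=\|w\|_q$ and
\[I(\sigma)=\int w^{q-1}\big(w-|\nabla H_\sigma\theta|\big).\]
We need an integrated form of the nonlinear lower bound of Constantin and Vicol \cite{CVi}; see \cite{Ca} for a semigroup proof of the latter on the torus. For $\sigma\leq1$, the bound $|\nabla H_\sigma\theta|\leq e^\sigma H_\sigma w$ gives
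\[I(\sigma)+2\sigma y^q\geq\langle w^{q-1},w-H_\sigma w\rangle\geq0.\]
On the other hand $\|\nabla H_\sigma\theta\|_q\lesssim\min(\sigma,1)^{(\alpha_q-1)/2}$, by interpolation between $L^2$ and $L^\infty$. So, if $y$ is large, $I(\sigma)\geq y^q/2$ for all $\sigma\geq Cy^{-2/(1-\alpha_q)}$. Consequently $c_*\int_0^\infty I(\sigma)\sigma^{-3/2}d\sigma+Cy^q$ is bounded below both by $cy^{q+1/(1-\alpha_q)}$ and by
\[\E(w^{q-1},w)\geq\frac{4(q-1)}{q^2}\E(w^{q/2}).\]
Multiply \eqref{grad} by $w^{q-2}$, integrate, and use \eqref{form} with $\phi=w^{q/2}$. For large $y$ we get
\[y'\leq-cy^{1+1/(1-\alpha_q)}+C(1+\|w\|_p)^{p/(p-2)}y.\]
When $q=p$ the negative term dominates, because $\alpha_p>2/p$. Thus $\|w\|_p\lesssim1$, after discarding an initial interval in case (a). The same inequality with $q=2$ then gives $\|w\|_2\lesssim1$. Using \eqref{bakry}, the equation and the integral of \eqref{bochner}, we arrive at
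\begin{equation}\label{wp}
\|w\|_q+\|\Lambda\theta\|_q+\|\partial_t\theta\|_q+\|S\|_2\lesssim1\qquad(q=2,p).
\end{equation}

\subsection{A Dini condition at each point}
Fix $(t_0,x_0)$ with $t_0>0$. Write $B_R=B(x_0,R)$, $I_R=(t_0-R,t_0]\cap[0,T]$ and, for dyadic $R\leq1$,
\[\mu(R)=R+\sup_{t\in I_R}R\,\|S(t)\|_{\aL^{4/3}(B_R)}.\]
We claim that
\begin{equation}\label{dini}
\sum_R\mu(R)\lesssim1.
\end{equation}
The terms with $R>1/4$ are bounded by \eqref{wp}. For $R\leq1/4$ and $t\in I_R$, put $f=\psi(t)-\psi_{4R}^\infty(t_0)$. By \eqref{ly}, \eqref{pieces} and \eqref{wp},
\[\|\nabla\partial_t\psi_{4R}^\infty\|_\infty\lesssim1+\int_{4R}^1\sigma^{-1-2/p}d\sigma\lesssim R^{-2/p}.\]
Hence $\|\nabla f\|_\infty\lesssim R^\alpha+R^{1-2/p}\lesssim R^\alpha$, while $\|\Delta f\|_p\lesssim1$. Taking in \eqref{cacc} a cut off function supported in $B_{2R}$ we get $R\|\nabla^2f\|_{\aL^2(B_R)}\lesssim R^\alpha$, which is summable. The rest,
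\[\psi_{4R}^\infty(t_0)=\psi_1^\infty(t_0)+\sum_{4R\leq R'\leq1/2}\psi_{R'}^{2R'}(t_0),\]
is a dyadic sum of functions which depend neither on $t$ nor on $R$. We sum first in $R$, using \eqref{c3} and \eqref{known}, and obtain a total $\lesssim1+\sum(R')^\alpha\lesssim1$. This proves \eqref{dini}. It follows that, for dyadic $r\leq1$,
\begin{equation}\label{m}
m(r)=\sum_{r\leq R\leq1}(r/R)^{3/4}\mu(R)\qquad\text{satisfies}\qquad\sum_rm(r)\lesssim1,\quad m(r)\geq r^{3/4}.
\end{equation}

\subsection{The iteration}
We bound $w(t_0,x_0)$ by the method of Kilpel\"ainen and Mal\'y \cite{KM}. We have $\|H_\sigma w\|_\infty\lesssim\sigma^{-1/p}$ for $\sigma\leq1$, and $\|\nabla H_\sigma\theta\|_\infty\lesssim1$ for $\sigma\geq1$. Therefore
\[|\nabla H_\sigma\theta|\leq H_\sigma w+C\min(\sigma^{1-1/p},1),\]
and \eqref{grad} shows that $(\partial_t+u\cdot\nabla+\Lambda)w\leq Sw+C$ when tested against nonnegative functions of $W^{1,2}$ supported in $\{w\geq1\}$.

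Let $l\geq1$, $z=(w-l)_+$, and let $\varphi=\varphi_r$ be the weight of Lemma \ref{weight}. We test against $z\varphi^2$. Since $\E(w,z\varphi^2)\geq\E(z,z\varphi^2)$, \eqref{w2} gives
\[\frac12\frac{d}{dt}\|z\varphi\|_2^2+\E(z\varphi)\leq\frac Cr\|z\varphi\|_2^2+\int S(z\varphi)^2+l\int(S+C)z\varphi^2.\]
The second term on the right is absorbed by means of \eqref{form}. To estimate the third, note that $\varphi V(\cdot,r)^{-1/4}\lesssim(R/r)^{1/4}V_R^{-3/4}$ where $\lambda\approx R$, by \eqref{w1}. Hence, for $t\in I_r$,
\[\|(S+C)\varphi V(\cdot,r)^{-1/4}\|_{L^{4/3}(B_1)}\lesssim m(r)/r.\]
Outside $B_1$ we use instead that $\varphi\lesssim r^{1/4}\leq m(r)/r$ and $\|(S+C)1_{\{w>1\}}\|_2\lesssim1$. By \eqref{sob}, the third term is $\lesssim l\,m(r)r^{-1}(r\E(z\varphi)+\|z\varphi\|_2^2)^{1/2}$. Altogether,
\begin{equation}\label{energy}
\frac{d}{dt}\|z\varphi\|_2^2+\E(z\varphi)\lesssim\frac1r\big(\|z\varphi\|_2^2+l^2m(r)^2\big)\qquad\text{on }I_r.
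\end{equation}

In case (a) we take $t_0\geq\tau/10$, $l_0=1$, and the largest dyadic $r_0\leq\min(1,\tau/10)$. In case (b) we take $r_0=1$ and $l_0=1+\|\nabla\theta_0\|_\infty$, so that for $l\geq l_0$ the function $z$ vanishes at $t=0$ and can be extended by zero to negative times. For $r\leq r_0$ and $l\geq l_0$ put
\[X(r,l)^2=\frac1r\int_{I_r}\|(w-l)_+\varphi_r\|_2^2\,dt,\qquad Y=X(r,l)+l\,m(r).\]
Integrating \eqref{energy} against a cut off in time gives
\[\sup_{I_{r/2}}\|z\varphi\|_2^2+\int_{I_{r/2}}\E(z\varphi)\lesssim Y^2.\]
On $B_r$ we have $\varphi^2\approx1/V_r$. So \eqref{sob} and $\|z\|_{\aL^3}^3\leq\|z\|_{\aL^2}\|z\|_{\aL^4}^2$ imply
\[\frac1r\int_{I_{r/2}}\|z\|_{\aL^3(B_r)}^3\,dt\lesssim Y^3.\]
Let $\sigma\leq1/2$ be dyadic and $b\geq1$. On $B_r$ we use $(w-l-bY)_+^2\leq z^3/(bY)$ and $\varphi_{\sigma r}^2\lesssim\sigma^{-2}/V_r$. Outside $B_r$ we use $\varphi_{\sigma r}^2\lesssim\sigma^{1/2}\varphi_r^2$. This gives
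\[X(\sigma r,l+bY)^2\leq C\big(\sigma^{-3}b^{-1}+\sigma^{1/2}\big)Y^2\leq Y^2/4,\]
once we fix $\sigma$ small and then $b$ large.

Now let $r_j=\sigma^jr_0$, $X_j=X(r_j,l_j)$ and $l_{j+1}=l_j+b(X_j+l_jm(r_j))$. The last inequality implies
\[l_{j+1}+2bX_{j+1}\leq(l_j+2bX_j)\big(1+2b\,m(r_j)\big).\]
Since $l_0+X_0\lesssim1$ by \eqref{wp}, it follows from \eqref{m} that $l_j+X_j\lesssim1$ for all $j$. The mean of $w$ over $I_{r_j}\times B_{r_j}$ is therefore bounded as $j\to\infty$, and $w(t_0,x_0)\lesssim1$ by continuity. Together with \eqref{known} and \eqref{wp}, this is the estimate of the theorem.

\subsection{Continuation}
In this paragraph constants may depend on $M$ and $\theta_0$. By case (b) and local elliptic estimates for $\psi$, both $\theta$ and $u$ are bounded in $W^{1,4}$. Also $\|u\|_{W^{2j,2}}\lesssim\|\theta\|_{W^{2j,2}}$, because the differential commutes with the Hodge laplacian. The Gagliardo-Nirenberg inequalities then give $\|[\Delta^j,u\cdot\nabla]\theta\|_{4/3}\lesssim\|\theta\|_{W^{2j,2}}$, so that
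\[\frac12\frac{d}{dt}\|\Delta^j\theta\|_2^2+\E(\Delta^j\theta)\lesssim\big(1+\|\Delta^j\theta\|_2\big)\|\Delta^j\theta\|_4.\]
By \eqref{sob} and Gronwall's lemma no Sobolev norm blows up, and the solution is global. \qed

\section{\textbf{Proof of Theorems \ref{alex} and \ref{complete}: the singular and non compact cases}}\label{slimit}

In both cases we approximate the metric $g$ by conformal metrics $g_j$ to which Theorem \ref{main} applies uniformly. The Dirichlet integral, the $L^2$ norm of $1$-forms and the expression $u\cdot\nabla\phi\,d\mathrm{vol}=d\psi\wedge d\phi$ are conformally invariant, so only the area changes. In this section the area is not normalized.

\subsection{The approximating surfaces}
Let $M$ be as in Theorem \ref{alex}. By a theorem of Richard \cite{Ri}, there is a smooth Ricci flow $g(\epsilon)$, $\epsilon>0$, with $K\geq-1$, whose distances converge uniformly to that of $M$ as $\epsilon\to0$. These metrics are conformal to one another, and $e^{-2\epsilon}g(\epsilon)$ increases as $\epsilon$ decreases. The limit $g$ is the measurable conformal metric of finite area which represents $M$ in Reshetnyak's theory \cite{Re,Ri}, and $\Delta$ is the generator of the Dirichlet integral in $L^2(g)$. We take $g_j=g(\epsilon_j)$ with $\epsilon_j\to0$. By \eqref{bg}, every unit ball of $g_j$ carries a fraction at least $c(D)$ of the total area. Thus $N$ is controlled by $D$, and the normalized $L^2$ norm is controlled by the mean square. A function $f$ with $\Lip f\leq A$ is the uniform limit of the functions $\inf_y(f(y)+A\,d_j(\cdot,y))$, which are $A$-Lipschitz for $g_j$.

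Now let $M$ be as in Theorem \ref{complete}. If it is compact we take $g_j=g$. Otherwise we use a conformal completion in the manner of \cite{Ho}. There is a smooth proper function $\varrho\geq0$ with $|\nabla\varrho|+|\Delta\varrho|\leq C$, where $C$ is absolute \cite[Chapter I, Theorem 4.2]{SY}. Take regular values $b_j\to\infty$, and let $\Omega_j$ be the component of $\{\varrho<b_j\}$ containing a fixed point $x_0$. On $\Omega_j$ put
\[g_j=e^{2f_j}g,\qquad f_j=F(b_j-\varrho),\]
where $F\geq0$ is smooth, $F(s)=-\log s$ for $s\leq1/2$, and $F(s)=0$ for $s\geq1$. This metric is conformally compact, hence complete and of bounded geometry. Its curvature $e^{-2f_j}(K-\Delta f_j)$ is at least $-C$, because $|F'|+|F''|\lesssim e^{2F}$. The function $e^{-f_j}$ is uniformly Lipschitz, so it is essentially constant on the $g$-ball of radius $ce^{-f_j(x)}$ around $x$. It follows that the unit balls of $g_j$ have area between $cv$ and $C$. After a fixed rescaling, Theorem \ref{main} applies with $N=N(v)$. We multiply the datum by $1$-Lipschitz cut off functions tending to one and supported where $g_j=g$.

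In either case we smooth the data by a short heat flow for $g_j$, and call $\theta_j$ the corresponding global solutions.

\subsection{Passage to the limit}
Let $a_j=d\mathrm{vol}_{g_j}/d\mathrm{vol}_g$, extended by zero outside $\Omega_j$. Then $a_j\to1$ almost everywhere, and boundedly on each compact set for large $j$. We regard $f\in L^2(g_j)$ as the element $\sqrt{a_j}f$ of $L^2(g)$.

\begin{lemma}\label{conv}
Suppose that $h_j\to h$ in $L^2$ in this sense. Then
\begin{itemize}
\item[(i)] $\Phi(\Lambda_j)h_j\to\Phi(\Lambda)h$ for every continuous $\Phi$ vanishing at infinity;
\item[(ii)] $d\Lambda_j^{-1}h_j\to d\Lambda^{-1}h$ in $L^2$;
\item[(iii)] if $\|dh_j\|_2$ is bounded, then $h\in W^{1,2}$ and $\Lambda_jh_j\to\Lambda h$ weakly.
\end{itemize}
\end{lemma}

\begin{proof}
Let $v_j=(1-\Delta_j)^{-1}h_j$. Along a subsequence, $v_j$ converges almost everywhere and weakly to some $v\in W^{1,2}$, and $dv_j\to dv$ weakly. Testing against $C_c^\infty$, which is dense in $W^{1,2}$, gives $v=(1-\Delta)^{-1}h$. The identity $\|v_j\|_2^2+\|dv_j\|_2^2=\langle h_j,v_j\rangle$ shows that both convergences are strong. Now (i) follows from the Stone-Weierstrass theorem.

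For (ii) we subtract the means if $M$ is compact; otherwise $M$ has infinite area and $\Lambda$ is injective. If $\Phi\in C_c(0,\infty)$, then $d\Lambda_j^{-1}\Phi(\Lambda_j)h_j$ has the form $d(1-\Delta_j)^{-1}\tilde\Phi(\Lambda_j)h_j$, so it converges by what we have just proved. The norm of the remainder tends to $\|h-\Phi(\Lambda)h\|_2$, which can be made arbitrarily small. For (iii), identify the weak limit by testing against $\Phi(\Lambda_j)\phi_j$, with $\Phi$ compactly supported and $\phi_j$ convergent.
\end{proof}

For $t\geq\tau$ the functions $\theta_j$ are uniformly Lipschitz and $\partial_t\theta_j$ is bounded in $L^2$. A subsequence therefore converges locally uniformly on $(0,\infty)\times M$ to some $\theta$. In the non compact case no energy escapes to infinity. Indeed, if $\chi=\min(1,d_j(\cdot,B(x_0,R))/R)$, then by \eqref{ims}
\[\frac{d}{dt}\|\chi\theta_j\|_2^2\lesssim\frac1R\|u_j\|_2\|\theta_j\|_4^2+\|\theta_j\|_2^2\sup_x\int\min\Big(\frac{d_j^2}{R^2},1\Big)k_j\,dy.\]
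The time integral of $\|\theta_j\|_4^2$ over bounded intervals is controlled by \eqref{sob} and the energy identity. The supremum is $O(R^{-1/2})$, since $\int d^2G_t\,dy\lesssim t+t^2$ by \eqref{ly} and the semigroup property. Hence $\theta_j(t)\to\theta(t)$ in $L^2$ for every $t>0$.

Lemma \ref{conv} now allows us to pass to the limit in the estimates, in the energy inequality, and in the equation tested against $\phi\in C_c^\infty$. For $t>0$ we have $\theta u\in L^2$, so the equation extends to all $\phi\in W^{1,2}$. The datum is attained because $|\langle\theta_j(t)-\theta_j(0),\phi\rangle|\leq C_\phi t$ for $\phi\in C_c^\infty$.

\subsection{Uniqueness}
For the data in question, $\theta$ is bounded in $W^{1,2}\cap W^{1,\infty}$ and $\partial_t\theta$ is bounded in $L^2$. We may therefore use it as a test function for any other weak solution $\tilde\theta$, after approximating it by functions piecewise constant in time. This gives
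\[\frac{d}{dt}\langle\tilde\theta,\theta\rangle=-2\E(\tilde\theta,\theta)+\int\tilde\theta\,(\tilde u-u)\cdot\nabla\theta.\]
Let $f=\tilde\theta-\theta$. We combine this identity with the two energy inequalities and with $\int\theta(\tilde u-u)\cdot\nabla\theta=0$, and obtain
\[\frac12\|f(t)\|_2^2\leq-\int_0^t\!\!\int f\,(\tilde u-u)\cdot\nabla\theta\leq\sup_t\|\nabla\theta\|_\infty\int_0^t\|f\|_2^2.\]
Thus $f=0$, and both theorems are proved. \qed

\begin{remark}[Linear estimates]\label{inherit}
By Lemma \ref{conv}, the bounds \eqref{facts} pass from the metrics $g_j$, for which they follow from \eqref{ly} and Bakry's inequalities, to any closed Alexandrov surface. So does the bound $\Lip(H_1f)\lesssim\|f\|_2$, which shows that the eigenfunctions are Lipschitz. These are the facts used in Section \ref{ssharp}.
\end{remark}

\begin{remark}[Convex domains]
The double of a bounded convex domain $\Omega\subset\mathbb{R}^2$ is a closed Alexandrov surface of nonnegative curvature. The reflection $\iota$ reverses its orientation, so $\theta\mapsto-\theta\circ\iota$ preserves \eqref{sqg}, and by uniqueness odd Lipschitz data give odd solutions. On odd functions $\Delta$ is the Dirichlet laplacian of $\Omega$. Hence, for Lipschitz data vanishing on $\partial\Omega$, the equation of \cite{CI,CIN} has a gradient bound up to the boundary which depends on $\Omega$ only through its diameter.
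\end{remark}

\begin{remark}[Scope]
We do not claim uniqueness for data which are only in $L^2$. Theorem \ref{sharp} relies on the conical point, and says nothing about the supercritical equation on a fixed smooth surface.
\end{remark}

\end{document}
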